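\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cnd}{Cnd}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\oInt}{\overline{\Int}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
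\newcommand{\oti}{\otimes}
\newcommand{\brho}{\bar\rho}

\begin{document}

\title[Approximately inner endomorphisms of arbitrary factors]
{Approximately inner endomorphisms\\ of arbitrary factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the approximately inner endomorphisms of a non-McDuff
factor form the representation category of a compact group. This group
is trivial for a full factor, and otherwise it has every compact
metrizable group as a quotient. As a result we classify the irreducible
approximately inner extensions of every non-McDuff factor. Their indices
are integers, and every positive integer occurs unless the factor is
full. For an arbitrary factor, we characterize centrally trivial
endomorphisms by commutation with approximately inner automorphisms, and
we prove the conjugation rule left open by Masuda and Tomatsu.
\end{abstract}

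\maketitle

\section{Introduction}

This paper has two aims. The first is to determine the tensor category
of approximately inner endomorphisms of any factor which is not McDuff.
The second is to characterize central triviality of endomorphisms with
no assumption of hyperfiniteness.

Approximate innerness and central triviality underlie the classification
of automorphisms \cite{C2}, of group actions \cite{Oc} and of subfactors
\cite{Po}. Masuda and Tomatsu \cite{MT} defined both notions for
endomorphisms with finite index. Extending a theorem of Kawahigashi,
Sutherland and Takesaki \cite{KST}, they described the set $\oInt_r(M)$
of approximately inner endomorphisms of rank $r$, and the set $\Cnd(M)$
of centrally trivial ones, when $M$ is hyperfinite. Their description
uses the flow of weights. For a general factor they asked whether
approximate innerness even passes to conjugates
\cite[before Corollary 3.18]{MT}.

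For automorphisms there is a general theory, due to Connes. Let $M_\om$
be the central sequence algebra of $M$. Then the following hold
\cite{C1,C2}:
\begin{enumerate}
\item[(a)] $M_\om=\C$ if and only if $\oInt(M)=\Int(M)$, that is, $M$ is
full;
\item[(b)] $M_\om$ is abelian if and only if $\oInt(M)/\Int(M)$ is
abelian, if and only if $M$ is not McDuff;
\item[(c)] if $M$ is McDuff, an automorphism is centrally trivial exactly
when it commutes with $\oInt(M)$ modulo $\Int(M)$.
\end{enumerate}
A countable abelian group is the dual of a compact abelian group. Our
main result says that, on passing from automorphisms to endomorphisms,
the abelian group in (b) becomes the dual of a general compact group, and
that no further restriction exists
(Theorems \ref{thm:tannaka}, \ref{thm:size}, \ref{thm:cnd},
\ref{thm:conj}).

\begin{mthm}
Let $M$ be an infinite factor with separable predual.
\begin{enumerate}
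\item Suppose that $M$ is not McDuff. Then every $\rho\in\oInt_r(M)$ is
centrally trivial, and $r=d(\rho)\in\N$. The approximately inner
endomorphisms form a tensor category equivalent to $\Rep(G_M)$ for a
canonical compact group $G_M$.
\item If $M$ is full, then $G_M$ is trivial. If $M$ is neither full nor
McDuff, then every compact metrizable group is a quotient of $G_M$.
\item For every $M$, an endomorphism $\si$ with finite index is centrally
trivial if and only if $[\theta\si]=[\si\theta]$ for all
$\theta\in\oInt(M)$.
\item For every $M$, if $\rho\in\oInt_r(M)$, then
$\brho\in\oInt_{d(\rho)^2/r}(M)$.
\end{enumerate}
\end{mthm}

A finite factor $M$ is covered by passing to $M\oti B(\ell^2)$, whose
sectors are the bimodules over $M$.

We obtain two applications. The first is a Galois correspondence. For a
non-McDuff factor $N$, the irreducible extensions $N\subset M$ which are
approximately inner in Popa's sense are classified by an open subgroup of
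$G_N$ together with an irreducible projective representation of it. Hence
the set of their indices is $\{1\}$ if $N$ is full, and is exactly $\N$
otherwise. A McDuff factor, in contrast, always has such extensions of
non-integer index (Theorem \ref{thm:sub}). The second application is that
every non-full factor is the fixed point algebra of a minimal action of
every compact metrizable group. In particular, every type II$_1$ factor
with property $\Gamma$ has irreducible subfactors of all integer indices
(Corollary \ref{cor:minimal}).

We now indicate what is borrowed. We use the basic facts on approximate
innerness from \cite[Section 2]{MT}. Comparing an intertwining sequence
with a faster copy of itself is Connes' idea in the proof of (b). The
forward implication in (3) is \cite[Lemma 4.7]{MT}, and the converse
extends (c) both to endomorphisms and to all factors. For type II$_1$
factors, Chen, Jones and Penneys \cite{CJP} constructed a braiding between
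approximately inner and centrally trivial bimodules. The unitary in the
proof of Theorem \ref{thm:cnd} is the analogue of their braiding. Our
infinite products in Section \ref{sec:actions} are modelled on product
type actions, and on cocycles over the hyperfinite quotient of an action
which is not strongly ergodic \cite{JS}.

We do not determine the category of approximately inner endomorphisms of
a McDuff factor. That problem contains Jones' problem on irreducible
subfactors of the hyperfinite factor, on which we make no progress
(Remark \ref{rem:last}).

\section{Approximate innerness and intertwining sequences}

We begin with notation. Factors have separable preduals, and they are
infinite unless the contrary is stated. We write $\End(M)_0$ for the set
of endomorphisms with finite index. For $\rho\in\End(M)_0$ we denote by
$d(\rho)$ its dimension, by $\phi_\rho$ its standard left inverse and by
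$[\rho]$ its sector. We set
$(\rho,\si)=\{T\mid T\rho(x)=\si(x)T\text{ for all }x\}$. There are
isometries $R\in(\id,\brho\rho)$ and $\bar R\in(\id,\rho\brho)$ such that
\begin{equation}\label{eq:conj}
\begin{gathered}
\bar R^*\rho(R)=R^*\brho(\bar R)=d(\rho)^{-1},\\
\phi_\rho(x)=R^*\brho(x)R,\qquad \phi_{\brho}(x)=\bar R^*\rho(x)\bar R.
\end{gathered}
\end{equation}
Moreover, $\phi_{\rho\si}=\phi_\si\phi_\rho$, and
\begin{equation}\label{eq:trace}
d(\si)\phi_\si(Tx)=d(\rho)\phi_\rho(xT)
\quad\text{for }T\in(\rho,\si),\ x\in M.
\end{equation}
See \cite{LR}. The last identity follows from the decomposition of the
standard left inverse recalled in the proof of \cite[Lemma 2.10]{MT}.

Let $\om$ be a free ultrafilter on a countable set, usually $\N$. A
bounded sequence is \emph{null} if it tends to $0$ strongly* along $\om$.
We denote by $M^\om$ the ultraproduct of \cite[Chapter 5]{Oc}, that is,
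the normalizer of the null sequences modulo the null sequences. We write
$M_\om\subset M^\om$ for the central sequence algebra, and
$\tau^\om\colon M^\om\to M$ for the faithful conditional expectation given
by the $\si$-weak limit. Every $\rho\in\End(M)_0$ acts on $M^\om$ termwise
\cite[Lemma 3.3]{MT1}, and this action is denoted by $\rho^\om$. For a
faithful normal state $\vph$ we put $\|x\|_\vph=\vph(x^*x)^{1/2}$ and
$\|x\|_\vph^\sharp=\vph(x^*x+xx^*)^{1/2}$. For any choice of $\om$, the
factor $M$ is full if and only if $M_\om=\C$ \cite{C1}, and it is McDuff
if and only if $M_\om$ is non-abelian \cite[Theorem 2.2.1]{C2}.

\subsection{Intertwining sequences}

Let $f^\nu(x)$ and $g^\nu(x)$ be elements of $M$ depending on $x\in M$.
We write $f(x)\approx g(x)$ if
\[
\lim_{\nu\to\om}\ \sup_{\|x\|\le1}
\big|\vph(f^\nu(x)-g^\nu(x))\big|=0\quad\text{for all }\vph\in M_*.
\]
This relation is preserved by adjoints, by multiplication by fixed
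elements and by normal bounded maps. We may also substitute for $x$ any
uniformly bounded expression in $x$ and $\nu$. A bounded sequence
$a=(a^\nu)_\nu$ is $\om$-centralizing exactly when $ax\approx xa$.

Let $\rho\in\End(M)_0$ and $r>0$. We consider bounded sequences
$v=(v^\nu)_\nu$ satisfying
\begin{equation}\label{eq:star}
\phi_\rho(vx)\approx r^{-1}xv,
\quad\text{or equivalently}\quad
\phi_\rho(xv^*)\approx r^{-1}v^*x.
\end{equation}

\begin{lem}\label{lem:member}
A sequence satisfying \eqref{eq:star} defines an element $v\in M^\om$,
and $va=\rho(a)v$ for all $a\in M$.
\end{lem}

\begin{proof}
Take a faithful normal state $\vph$, and set $\psi=\vph\circ\phi_\rho$.
Let $y$ be a null sequence. Omitting the index $\nu$, we have
\[
\|yv\|_\vph^2=r\psi(vv^*y^*y)+o(1),\qquad
\|yv^*\|_\psi^2=r^{-1}\vph(y^*yv^*v)+o(1).
\]
Both expressions tend to $0$ by the Cauchy--Schwarz inequality. Hence $v$
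normalizes the null sequences.

Next set $y=va-\rho(a)v$. By \eqref{eq:star},
\begin{align*}
\phi_\rho(yx)&=\phi_\rho(vax)-a\phi_\rho(vx)\approx0,\\
xy&\approx r\phi_\rho(vx)a-r\phi_\rho(vx\rho(a))=0.
\end{align*}
Substituting $x=y^*$, we get $\psi(yy^*)\to0$ and $\vph(y^*y)\to0$.
\end{proof}

We denote by $V_r(\rho)\subset M^\om$ the space of these elements. We
write $V_r^\om(\rho)$ when the ultrafilter must be shown. Note that
$V_1(\id)=M_\om$.

\begin{lem}\label{lem:rules}
Let $\rho,\si\in\End(M)_0$ and $r,s>0$. Then one has the following:
\begin{enumerate}
\item $V_r(\rho)^*V_r(\rho)\subset M_\om$.
\item $V_r(\rho)V_s(\si)\subset V_{rs}(\rho\si)$.
\item $TV_r(\rho)\subset V_{rd(\si)/d(\rho)}(\si)$ for $T\in(\rho,\si)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v,w\in V_r(\rho)$ we have
$v^*wx\approx r\phi_\rho(wxv^*)\approx xv^*w$, which gives (1). For
$v\in V_r(\rho)$ and $w\in V_s(\si)$ we have
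\[
\phi_\si\phi_\rho(vwx)\approx r^{-1}\phi_\si(wxv)\approx(rs)^{-1}xvw,
\]
which gives (2). Statement (3) follows from \eqref{eq:trace}.
\end{proof}

\begin{defn}[{\cite[Definition 2.4]{MT}}]\label{def:app}
We say that $\rho\in\End(M)_0$ is \emph{approximately inner of rank $r$},
and write $\rho\in\oInt_r(M)$, if there are sequences of partial
isometries $(v_i^\nu)_\nu$, $1\le i\le[r]+1$, with the following
properties:
\begin{enumerate}
\item $v_i^\nu$ is an isometry for $i\le[r]$, and $v^\nu_{[r]+1}=0$ if
$r\in\N$;
\item $\sum_iv_i^\nu(v_i^\nu)^*=1$;
\item each $(v_i^\nu)_\nu$ satisfies \eqref{eq:star} as $\nu\to\infty$.
\end{enumerate}
We call the resulting family $(v_i)_i$ in $V_r(\rho)$ a \emph{basis}.
\end{defn}

We will use the following results of Masuda and Tomatsu.

\begin{prop}[{\cite[Proposition 2.8, Lemmas 2.10, 2.12]{MT}}]
\label{prop:MT}
Let $\rho,\si\in\End(M)_0$.
\begin{enumerate}
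\item If $0$ is the only projection $z\in M^\om$ with $zV_r(\rho)=0$,
then $\rho\in\oInt_r(M)$.
\item One has $\rho\in\oInt_r(M)$ if and only if
$\rho_i\in\oInt_{rd(\rho_i)/d(\rho)}(M)$ for every irreducible component
$\rho_i$ of $\rho$.
\item If $\rho\in\oInt_r(M)$ and $\si\in\oInt_s(M)$, then
$\rho\si\in\oInt_{rs}(M)$.
\end{enumerate}
\end{prop}

To match (1) with \cite{MT}, note that $V_r(\rho)\oti e_{10}$ is the
$(1,0)$-corner of the central sequence algebra in \cite[Lemma 2.6]{MT}.
The hypothesis of (1) then implies that $1\oti e_{00}$ has central
support $1$ in that algebra.

\subsection{The conjugation rule}

The next lemma is proved for automorphisms in
\cite[Proposition 4.1]{AHHM}.

\begin{lem}\label{lem:single}
If $\rho$ is irreducible and $V_r(\rho)\neq0$, then $\rho\in\oInt_r(M)$.
\end{lem}

\begin{proof}
Take $0\neq v\in V_r(\rho)$. The element $h=\tau^\om(vv^*)$ is non-zero
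and commutes with $\rho(M)$, so it is a positive scalar. Let
$z=(z^\nu)_\nu$ be a projection with $zV_r(\rho)=0$. Fix a faithful normal
state $\vph$ and a dense sequence in $M_*$. For each $\nu$, choose an
index $n(\nu)$ such that $w^\nu=v^{n(\nu)}$ satisfies \eqref{eq:star} up
to $1/\nu$ on the first $\nu$ functionals of that sequence, and such that
\[
|\vph(z^\nu w^\nu(w^\nu)^*)-h\vph(z^\nu)|<1/\nu.
\]
Then $w\in V_r(\rho)$. Hence
$h\vph(\tau^\om(z))=\vph(\tau^\om(zww^*))=0$, and $z=0$. Now apply
Proposition \ref{prop:MT} (1).
\end{proof}

\begin{thm}\label{thm:conj}
Let $M$ be an infinite factor and $\rho\in\oInt_r(M)$. Then
$\brho\in\oInt_{d(\rho)^2/r}(M)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:MT} (2), we may assume that $\rho$ is
irreducible. Put $d=d(\rho)$. Take $0\ne v\in V_r(\rho)$, and set
$\bar v^\nu=\brho(v^\nu)^*R$. Using \eqref{eq:conj} and \eqref{eq:star},
we obtain
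\begin{align*}
\phi_{\brho}(\bar vx)
&=\bar R^*\rho\brho(v^*)\rho(R)\rho(x)\bar R
=d^{-1}v^*\rho(x)\bar R\\
&\approx rd^{-1}\phi_\rho(\rho(x)\bar Rv^*)
=rd^{-1}xR^*\brho(\bar R)\brho(v^*)R
=rd^{-2}x\bar v.
\end{align*}
Thus $\bar v\in V_{d^2/r}(\brho)$. Since
$\bar R^*\rho^\om(\bar v)=d^{-1}v^*$, we have $\bar v\neq0$. The assertion
follows from Lemma \ref{lem:single}.
\end{proof}

\subsection{Slow and fast copies}

Let $\Om$ be the ultrafilter on $\N^2$ defined by
$\lim_\Om=\lim_{\mu\to\om}\lim_{\nu\to\om}$. We recall the standard
description of the normalizer. A bounded sequence $(x^\nu)_\nu$ normalizes
the null sequences if and only if, for every $\varepsilon>0$, there are
$\delta>0$ and $I\in\om$ such that
\[
\|x^\nu y\|_\vph^\sharp+\|yx^\nu\|_\vph^\sharp<\varepsilon
\quad\text{whenever }\nu\in I,\ \|y\|\le1,\ \|y\|_\vph^\sharp<\delta.
\]
It follows that
\[
j_1(x)=(x^\mu)_{(\mu,\nu)},\qquad j_2(x)=(x^\nu)_{(\mu,\nu)}
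\]
define embeddings $M^\om\to M^\Om$. They are the identity on $M$, they
intertwine $\rho^\om$ with $\rho^\Om$, and they map $V_r^\om(\rho)$ into
$V_r^\Om(\rho)$.

\begin{lem}\label{lem:scales}
Let $x,y\in M^\om$ and $v\in V_r(\rho)$.
\begin{enumerate}
\item One has $j_2(v)j_1(x)=j_1(\rho^\om(x))j_2(v)$. In particular,
$j_2(M_\om)$ commutes with $j_1(M^\om)$.
\item If $j_1(x)=j_2(y)$, then $x\in M$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma \ref{lem:member} to $a=x^\mu$ for each $\mu$. For
(2), the $\si$-weak lower semicontinuity of the norm gives
\[
\|x^\mu-\tau^\om(y)\|_\vph^\sharp
\le\lim_{\nu\to\om}\|x^\mu-y^\nu\|_\vph^\sharp.
\]
The right hand side tends to $0$ as $\mu\to\om$.
\end{proof}

\section{Centrally trivial endomorphisms}

An endomorphism $\si\in\End(M)_0$ is \emph{centrally trivial} if
$\si^\om=\id$ on $M_\om$. By passing to subsequences, one sees that this
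holds if and only if $\si(x^\nu)-x^\nu\to0$ strongly* for every
centralizing sequence. So the notion does not depend on $\om$. The set
$\Cnd(M)$ is closed under direct sums \cite[Theorem 4.6]{MT}.

\subsection{Semicontinuity of intertwiners}

Let $M$ and $Q$ be von Neumann algebras with separable preduals. Let
$\Hom(M,Q)$ be the set of unital normal $*$-homomorphisms. Take a norm
dense sequence $(\psi_j)_j$ in the unit ball of $Q_*$, a strongly* dense
sequence $(x_j)_j$ in the unit ball of $M$, and a faithful normal state
$\chi$ on $Q$. We set
\[
D(\al,\beta)=\sum_j2^{-j}\big(\|\psi_j\circ\al-\psi_j\circ\beta\|
+\|\al(x_j)-\beta(x_j)\|_\chi^\sharp\big).
\]
Homomorphisms which converge pointwise $\si$-weakly to a homomorphism
converge pointwise strongly*. Hence $D(\al_k,\al)\to0$ exactly when
$\|\psi\circ\al_k-\psi\circ\al\|\to0$ for all $\psi\in Q_*$. We denote the
unit ball of the intertwiner space $(\al,\beta)\subset Q$ by
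$(\al,\beta)_1$.

\begin{lem}\label{lem:semi}
The metric $D$ is complete. Let $\al,\beta\in\Hom(M,Q)$, and let
$\mathcal U$ be a $\si$-weak neighborhood of $0$ in $Q$. Then there exists
$\delta>0$ such that
\[
(\al',\beta')_1\subset(\al,\beta)_1+\mathcal U
\quad\text{whenever }D(\al,\al')\le\delta,\ D(\beta,\beta')\le\delta.
\]
\end{lem}

\begin{proof}
A Cauchy sequence $(\al_k)_k$ converges to a normal unital completely
positive map $\al$, and $\al_k(x_j)\to\al(x_j)$ strongly*. So every $x_j$
lies in the multiplicative domain of $\al$, and $\al$ is a homomorphism.

Suppose that the second assertion fails. Then there are $\al_k\to\al$,
$\beta_k\to\beta$, and elements $T_k\in(\al_k,\beta_k)_1$ which do not lie
in $(\al,\beta)_1+\mathcal U$. We may assume that $T_k$ converges
$\si$-weakly to some $T$. Since $\al_k(x)$ and $\beta_k(x)$ converge
strongly*, we get $T\in(\al,\beta)_1$. Thus $T_k\in T+\mathcal U$ for
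large $k$, a contradiction.
\end{proof}

Below we set
$\mathcal U_n=\{y\in Q\mid|\psi_j(y)|<1/n\text{ for }j\le n\}$.

\subsection{The commutation theorem}

\begin{thm}\label{thm:cnd}
Let $M$ be an infinite factor and $\si\in\End(M)_0$. Then the following
statements are equivalent:
\begin{enumerate}
\item $\si\in\Cnd(M)$.
\item $[\rho\si]=[\si\rho]$ for all $r>0$ and all $\rho\in\oInt_r(M)$.
\item $[\theta\si]=[\si\theta]$ for all $\theta\in\oInt(M)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). Take a basis $(v_i)_i$ of $V_r(\rho)$, and set
$c=\sum_i\si^\om(v_i)v_i^*$. By Lemma \ref{lem:rules} (1), $\si^\om$ fixes
$v^*w$ for $v,w\in V_r(\rho)$. It follows that $c$ is unitary and that
$cv=\si^\om(v)$ for all $v\in V_r(\rho)$.

The same computation applies in $M^\Om$ to the families $(j_1(v_i))_i$ and
$(j_2(v_i))_i$. So $j_1(c)v=\si^\Om(v)=j_2(c)v$ for all
$v\in V_r^\Om(\rho)$. Hence $j_1(c)=j_2(c)$, and $c\in M$ by Lemma
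\ref{lem:scales}. For $x\in M$ we have
\[
c\rho\si(x)v_i=cv_i\si(x)=\si^\om(v_ix)=\si\rho(x)cv_i.
\]
Therefore $c\in(\rho\si,\si\rho)$.

(2)$\Rightarrow$(3) is clear.

(3)$\Rightarrow$(1). Suppose that $\si\notin\Cnd(M)$. Then some
irreducible component $\si_0$ of $\si$ is not centrally trivial. We
construct $\theta\in\oInt(M)$ with $(\si,\theta\si_0\theta^{-1})=0$, which
contradicts (3).

\smallskip\noindent\textbf{Step I.}
Take a projection $p\in M_\om$ with $\si_0^\om(p)\ne p$, and set
$u=1+(i-1)p$. The element $\kappa=\tau^\om(u\si_0^\om(u)^*)$ commutes with
$\si_0(M)$, so it is a scalar. If $|\kappa|=1$, then
$\si_0^\om(u)=\bar\kappa u$. Both $u$ and $\si_0^\om(u)$ have spectrum
$\{1,i\}$, so this would force $\kappa=1$ and $\si_0^\om(p)=p$. Hence
$|\kappa|<1$. After passing to a subsequence, we obtain a centralizing
sequence of unitaries $(u^\nu)_\nu$ such that
$u^\nu\si_0(u^\nu)^*\to\kappa$ $\si$-weakly.

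\smallskip\noindent\textbf{Step II.}
We choose unitaries $U_0=1$ and $U_n=U_{n-1}u^{\nu(n)}$ inductively. Put
$\theta_n=\Ad U_n$ and $z_n=U_n\si_0(U_n)^*$, so that
$\theta_n\si_0\theta_n^{-1}=\Ad z_n\circ\si_0$. The map
$\theta\mapsto\theta\si_0\theta^{-1}$ is continuous from the Polish group
$\Aut(M)$ to $\Hom(M,M)$. By Lemma \ref{lem:semi}, there is a closed
neighborhood $\mathcal W_n$ of $\theta_n$ such that
\begin{equation}\label{eq:nbhd}
(\si,\theta\si_0\theta^{-1})_1\subset z_n(\si,\si_0)_1+\mathcal U_n
\quad\text{for }\theta\in\mathcal W_n.
\end{equation}
We may arrange that $\mathcal W_n\subset\mathcal W_{n-1}$, and that
$\mathcal W_n$ has diameter at most $2^{-n}$ in a complete metric on
$\Aut(M)$, provided that $\theta_n$ is interior to $\mathcal W_{n-1}$.

As $\nu\to\infty$, we have $\Ad(U_{n-1}u^\nu)\to\theta_{n-1}$, and
$U_{n-1}u^\nu\si_0(U_{n-1}u^\nu)^*\to\kappa z_{n-1}$ $\si$-weakly. So for
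large $\nu(n)$ the automorphism $\theta_n$ is interior to
$\mathcal W_{n-1}$, and
\[
|\psi_j(z_n)-\kappa\psi_j(z_{n-1})|\le2^{-n}\quad\text{for }j\le n.
\]

\smallskip\noindent\textbf{Step III.}
The sequence $\theta_n$ converges to some
$\theta\in\oInt(M)\cap\bigcap_n\mathcal W_n$. Since $|\kappa|<1$, we have
$z_n\to0$ $\si$-weakly. The space $(\si,\si_0)$ is finite dimensional, so
\eqref{eq:nbhd} yields $(\si,\theta\si_0\theta^{-1})=0$.
\end{proof}

\section{Non-McDuff factors}

In this section $M$ is an infinite factor which is not McDuff. Thus
$M_\om$ is abelian for every free ultrafilter $\om$ on a countable set.
For a basis $(v_i)_i$ of $V_r(\rho)$, we put
\[
g_{ik}=j_1(v_i)^*j_2(v_k)\in M_\Om,
\quad\text{so that}\quad
j_2(v_k)=\sum_ij_1(v_i)g_{ik}.
\]

\subsection{Central triviality and the rank}

\begin{lem}\label{lem:central}
Let $\rho\in\oInt_r(M)$. Then $M_\om$ commutes with $V_r(\rho)$, and
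$\rho\in\Cnd(M)$.
\end{lem}

\begin{proof}
Let $a\in M_\om$ and $v\in V_r(\rho)$. We have
\[
j_2(v)=\sum_ij_1(v_i)\big(j_1(v_i)^*j_2(v)\big).
\]
The element $j_2(a)$ commutes with $j_1(v_i)$ by Lemma \ref{lem:scales}
(1). It also commutes with $j_1(v_i)^*j_2(v)$, because both lie in the
abelian algebra $M_\Om$. Hence $av=va$.

Using this and Lemma \ref{lem:scales} (1) again, we get
\[
j_1(\rho^\om(a))j_2(v_k)=j_2(v_k)j_1(a)
=\sum_ij_1(v_ia)g_{ik}=j_1(a)j_2(v_k).
\]
Multiply by $j_2(v_k)^*$ on the right and sum over $k$. This gives
$\rho^\om(a)=a$.
\end{proof}

\begin{lem}\label{lem:rank}
If $\rho\in\oInt_r(M)$, then $r=d(\rho)\in\N$.
\end{lem}

\begin{proof}
Set $s=\sum_iv_i^*v_i\in M_\om$. Since $M_\Om$ is abelian,
\[
j_1(s)=\sum_{i,k}g_{ik}g_{ik}^*=\sum_{i,k}g_{ik}^*g_{ik}=j_2(s).
\]
So $s\in M\cap M_\om=\C$. Substituting $x=v_i^*$ in \eqref{eq:star} and
summing over $i$, we obtain $s=r$. On the other hand, $s-[r]$ is a
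projection. Hence $r\in\N$, and the basis consists of $r$ isometries with
orthogonal ranges.

Put $d=d(\rho)$ and $\bar r=d^2/r$. By Theorem \ref{thm:conj},
$\brho\in\oInt_{\bar r}(M)$. So $\bar r\in\N$, and $V_{\bar r}(\brho)$ has
a basis $(w_j)_{j=1}^{\bar r}$ of isometries. By Lemma \ref{lem:rules},
the elements $\bar R$ and $v_iw_j$ lie in $V_{d^2}(\rho\brho)$, while $R$
and $w_jv_i$ lie in $V_{d^2}(\brho\rho)$. Hence
\[
\bar R=\sum_{i,j}v_iw_ja_{ij},\qquad R=\sum_{i,j}w_jv_ib_{ji}
\]
with $a_{ij},b_{ji}\in M_\om$. By \eqref{eq:conj} and Lemma
\ref{lem:central},
\[
d^{-1}v_k=\bar R^*\rho(R)v_k=\bar R^*v_kR
=\sum_iv_i\sum_ja_{kj}^*b_{ji}.
\]
Thus $\sum_ja_{kj}^*b_{ji}=d^{-1}\delta_{ki}$. Evaluating at a character
of $M_\om$, we see that $r\le\bar r$. Exchanging $\rho$ and $\brho$ gives
$\bar r\le r$. Therefore $r=d$.
\end{proof}

\subsection{The compact group}

Let $\mathcal A(M)$ be the full subcategory of $\End(M)_0$ whose objects
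are the approximately inner endomorphisms, of any rank. By Lemma
\ref{lem:rank}, Proposition \ref{prop:MT} and Theorem \ref{thm:conj}, it
is closed under composition, direct sums, subobjects and conjugates. For
$\rho\in\mathcal A(M)$ we write $V(\rho)=V_{d(\rho)}(\rho)$.

\begin{lem}\label{lem:flip}
For $\rho,\si\in\mathcal A(M)$ there is a unique unitary
$\varepsilon(\rho,\si)\in(\rho\si,\si\rho)$ such that
\begin{equation}\label{eq:flip}
\varepsilon(\rho,\si)vw=wv\quad\text{for all }v\in V(\rho),\ w\in V(\si).
\end{equation}
\end{lem}

\begin{proof}
Take bases $(v_i)_i$ of $V(\rho)$ and $(w_j)_j$ of $V(\si)$. Define the
unitary
\[
\varepsilon=\sum_{i,j}w_jv_iw_j^*v_i^*\in M^\om.
\]
It satisfies $\varepsilon v_iw_j=w_jv_i$. Any $v$ and $w$ are combinations
of the basis elements with coefficients in $M_\om$. By Lemma
\ref{lem:central}, these coefficients commute with each other and with the
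bases. So $\varepsilon$ satisfies \eqref{eq:flip}. It is the only element
of $M^\om$ which does so, because $\sum_{i,j}v_iw_j(v_iw_j)^*=1$.

Apply the same argument in $M^\Om$ to the images of the bases under $j_1$
and under $j_2$. By uniqueness, $j_1(\varepsilon)=j_2(\varepsilon)$. Hence
$\varepsilon\in M$ by Lemma \ref{lem:scales} (2). Finally, for $x\in M$,
\[
\varepsilon\rho\si(x)v_iw_j=\varepsilon v_iw_jx=w_jv_ix
=\si\rho(x)\varepsilon v_iw_j.
\qedhere
\]
\end{proof}

\begin{thm}\label{thm:tannaka}
Let $M$ be an infinite factor which is not McDuff. Then $\varepsilon$ is a
unitary symmetry on $\mathcal A(M)$. There is a compact group $G_M$,
unique up to isomorphism, such that $(\mathcal A(M),\varepsilon)$ is
equivalent to $\Rep(G_M)$ as a symmetric $C^*$-tensor category.
\end{thm}

\begin{proof}
Fix a character $\chi$ of the $C^*$-algebra $M_\om$. Let $F(\rho)$ be the
quotient of $V(\rho)$ by the null space of the form $\chi(w^*v)$. This is a
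Hilbert space of dimension $d(\rho)$, and any basis of $V(\rho)$ gives an
orthonormal basis. By Lemma \ref{lem:rules} (3), the formula $F(T)v=Tv$
makes $F$ a $*$-functor. It is faithful, since $\mathcal A(M)$ is
semisimple and $F$ vanishes on no non-zero object.

Let $v,v'\in V(\rho)$ and $w,w'\in V(\si)$. By Lemma \ref{lem:central},
\[
(v'w')^*vw=(v'^*v)(w'^*w).
\]
So $v\oti w\mapsto vw$ is a unitary from $F(\rho)\oti F(\si)$ onto
$F(\rho\si)$. These unitaries are clearly associative. They are natural,
because $T\rho(S)vw=(Tv)(Sw)$ for $T\in(\rho,\rho')$ and $S\in(\si,\si')$.
Thus $F$ is a unitary tensor functor.

By \eqref{eq:flip}, $F(\varepsilon(\rho,\si))$ is the flip. Since $F$ is
faithful, $\varepsilon$ satisfies the axioms of a symmetry, and $F$ is a
symmetric fiber functor. We now apply Tannaka--Krein duality in the form of
\cite{DR}; see also \cite[Appendix B]{HM}. The group $G_M$ of unitary
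monoidal automorphisms of $F$ is compact, and $F$ induces an equivalence
onto $\Rep(G_M)$. The symmetric category determines $G_M$ up to
isomorphism.
\end{proof}

\section{Actions of compact group duals on non-full factors}
\label{sec:actions}

\subsection{Construction of the actions}

Let $G$ be a compact metrizable group. By a representation $\pi$ we mean a
finite dimensional unitary representation, on a Hilbert space $H_\pi$ with
a fixed orthonormal basis. We write $\tr$ for the normalized trace on
$B(H_\pi)$, and set $Q_\pi=B(H_\pi)\oti M$.

When $M$ is infinite, we fix isometries $s^\pi_i\in M$,
$1\le i\le\dim\pi$, with $\sum_is_i^\pi(s_i^\pi)^*=1$. They give an
isomorphism from $Q_\pi$ onto $M$, namely
$y\mapsto\sum_{i,j}s_i^\pi y_{ij}(s_j^\pi)^*$. Through it, a homomorphism
$\al_\pi\colon M\to Q_\pi$ becomes an endomorphism $\rho_\pi$ of $M$.

\begin{thm}\label{thm:action}
Let $M$ be a non-full factor, finite or infinite. Then there are
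homomorphisms $\al_\pi\in\Hom(M,Q_\pi)$, one for each representation $\pi$
of $G$, with the following properties:
\begin{enumerate}
\item $\al_1=\id$ and $(\id\oti\al_\si)\circ\al_\pi=\al_{\pi\oti\si}$.
\item $(\al_\pi,\al_\si)=\Hom_G(H_\pi,H_\si)\oti1$.
\item If $M$ is infinite, then $d(\rho_\pi)=\dim\pi$ and
$\rho_\pi\in\oInt_{\dim\pi}(M)$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step I.} We prepare central sequences of projections.

Since $M_\om\neq\C$, there is a centralizing sequence of projections
$(p^\nu)_\nu$ which converges $\si$-weakly to a scalar $t\in(0,1)$. Given a
finite dimensional abelian subalgebra $A\subset M$, we may assume that all
$p^\nu$ commute with $A$. Indeed, set $y^\nu=\sum_qqp^\nu q$, where $q$
runs over the minimal projections of $A$. Then $y^\nu-p^\nu$ and
\[
y^\nu-(y^\nu)^2=\sum_qqp^\nu(1-q)p^\nu q
\]
tend to $0$ strongly*. So we can replace $p^\nu$ by $1_{[1/2,1]}(y^\nu)$.

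\smallskip\noindent\textbf{Step II.} We prepare a sequence in $G$.

Take a countable dense subset of $G$, and a sequence $(g_n)_n$ in which
every finite word in that subset occurs infinitely often as a consecutive
block. For a representation $\pi$, define maps on $B(H_\pi)$ by
\[
S_n=(1-t)\id+t\Ad\pi(g_n).
\]
Let $P_\pi$ be the trace preserving expectation onto $\pi(G)'$. We claim
that for every $m$,
\begin{equation}\label{eq:walk}
S_{m+1}S_{m+2}\cdots S_n\longrightarrow P_\pi\quad\text{as }n\to\infty.
\end{equation}
Each $S_n$ commutes with $P_\pi$ and is a contraction for the
Hilbert--Schmidt norm. It preserves the norm of $b$ only if $b$ commutes
with $\pi(g_n)$. Some finite word $h_1,\dots,h_l$ satisfies
$\{\pi(h_1),\dots,\pi(h_l)\}'=\pi(G)'$. The corresponding product has norm
less than $1$ on the finite dimensional space $\ker P_\pi$. This word
occurs infinitely often, which proves the claim.

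\smallskip\noindent\textbf{Step III.} We define the approximating actions.

We will choose mutually commuting projections $p_1,p_2,\dots$ in $M$. Set
$W_0(\pi)=1$ and
\begin{gather*}
W_n(\pi)=W_{n-1}(\pi)u_n(\pi),\qquad
u_n(\pi)=\pi(g_n)\oti p_n+1\oti(1-p_n),\\
\al_\pi^n(x)=W_n(\pi)(1\oti x)W_n(\pi)^*,\qquad
\Phi_\pi^n(y)=(\tr\oti\id)(W_n(\pi)^*yW_n(\pi)).
\end{gather*}
Suppose that $p_1,\dots,p_{n-1}$ are given. Let $p_n=p^\nu$ run through a
sequence as in Step I which commutes with them. As $\nu\to\infty$, the
following hold for every $\pi$:
\begin{enumerate}
\item[(a)] $D(\al_\pi^n,\al_\pi^{n-1})\to0$;
\item[(b)] $\|\vph\circ\Phi_\pi^n-\vph\circ\Phi_\pi^{n-1}\|\to0$ for
$\vph\in M_*$;
\item[(c)] $W_n(\pi)bW_n(\pi)^*\to W_{n-1}(\pi)S_n(b)W_{n-1}(\pi)^*$
$\si$-weakly for $b\in B(H_\pi)$, where $b$ is identified with $b\oti1$.
\end{enumerate}
For (a), write $p=p_n$ and observe that
\[
\Ad u_n(\pi)(1\oti x)-1\oti x
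=(\pi(g_n)-1)\oti px(1-p)+(\pi(g_n)^*-1)\oti(1-p)xp.
\]
For $\vph\in M_*$, the functionals $x\mapsto\vph(px(1-p))$ and
$x\mapsto\vph((1-p)xp)$ have norm at most $\|[p,\vph]\|$. This gives (a).
Statement (b) follows from
$\|[u_n(\pi),\tr\oti\vph]\|\le2\|[p,\vph]\|$. Statement (c) follows from
\[
u_n(\pi)bu_n(\pi)^*=\Ad\pi(g_n)(b)\oti p+b\oti(1-p)
\]
and the $\si$-weak convergence $p^\nu\to t$.

Let $\pi_1,\pi_2,\dots$ represent all equivalence classes of
representations. Fix a dense sequence $(\vph_j)_j$ in the unit ball of
$M_*$, and use the notation of Lemma \ref{lem:semi} for each $Q_\pi$. Once
$p_n$ is chosen, that lemma gives $\delta_n\in(0,1)$ with the following
property. If $\pi\in\{\pi_1,\dots,\pi_n\}$ and
$D(\beta,\al_\pi^n)\le\delta_n$, then
\begin{equation}\label{eq:relcomm}
(\beta,\beta)_1\subset
\{W_n(\pi)bW_n(\pi)^*\mid b\in B(H_\pi),\ \|b\|\le1\}+\mathcal U_n.
\end{equation}
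Put $\delta_0=1$. By (a), (b) and (c), we can choose $p_n$ so that for
$\pi\in\{\pi_1,\dots,\pi_n\}$, $j\le n$ and $\|b\|\le1$,
\begin{gather}
D(\al_\pi^n,\al_\pi^{n-1})\le2^{-n}\min_{m<n}\delta_m,\qquad
\|\vph_j\circ\Phi_\pi^n-\vph_j\circ\Phi_\pi^{n-1}\|\le2^{-n},
\label{eq:cauchy}\\
\big|\psi_j\big(W_n(\pi)bW_n(\pi)^*
-W_{n-1}(\pi)S_n(b)W_{n-1}(\pi)^*\big)\big|\le2^{-n}.
\label{eq:weak}
\end{gather}

\smallskip\noindent\textbf{Step IV.} We prove (1) and (2).

By \eqref{eq:cauchy}, the limit $\al_\pi=\lim_n\al_\pi^n$ exists in
$\Hom(M,Q_\pi)$ for every $\pi$. Moreover,
$D(\al_\pi,\al_\pi^n)\le\delta_n$ for $\pi\in\{\pi_1,\dots,\pi_n\}$. Since
the $p_k$ commute, $W_n(\pi)$ has the form $\sum_q\pi(g_q)\oti q$. Here $q$
runs over a finite partition of unity, and $g_q\in G$ does not depend on
$\pi$. Hence (1) holds for $\al^n$, and
$\Hom_G(H_\pi,H_\si)\oti1\subset(\al_\pi^n,\al_\si^n)$. Both statements
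pass to the limit.

By considering $\pi\oplus\si$, we reduce (2) to the inclusion
$(\al_\pi,\al_\pi)\subset\pi(G)'\oti1$. We may assume that $\pi$ is one of
the $\pi_k$. Let $T\in(\al_\pi,\al_\pi)_1$. By \eqref{eq:relcomm}, there
are contractions $b_n\in B(H_\pi)$ such that
$T-W_n(\pi)b_nW_n(\pi)^*\to0$ $\si$-weakly. Fix $j$. For large $m$ and
$n>m$, repeated use of \eqref{eq:weak} gives
\[
\big|\psi_j\big(W_n(\pi)b_nW_n(\pi)^*
-W_m(\pi)\,S_{m+1}\cdots S_n(b_n)\,W_m(\pi)^*\big)\big|\le2^{-m}.
\]
The unitary $W_m(\pi)$ commutes with $\pi(G)'\oti1$. So \eqref{eq:walk}
shows that
\[
W_n(\pi)b_nW_n(\pi)^*-P_\pi(b_n)\oti1\longrightarrow0
\quad\si\text{-weakly}.
\]
Therefore $T\in\pi(G)'\oti1$.

\smallskip\noindent\textbf{Step V.} We prove (3).

By (1) and (2), $\al$ is a free action of the dual of $G$. As usual
\cite{NT,Ro}, $\pi\mapsto\rho_\pi$ is then a fully faithful unitary tensor
functor from $\Rep(G)$ to $\End(M)_0$. An intertwiner $T$ of
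representations is sent to $\sum_{k,i}s_k^\si T_{ki}(s_i^\pi)^*$, and the
tensor structure is
\[
U_{\pi,\si}=\sum_{i,k}\rho_\pi(s_k^\si)s_i^\pi(s^{\pi\oti\si}_{(i,k)})^*
\in(\rho_{\pi\oti\si},\rho_\pi\rho_\si).
\]
In particular, $d(\rho_\pi)=\dim\pi$.

Let $\pi$ be irreducible. By \eqref{eq:cauchy}, there is a normal unital
completely positive map $\Phi_\pi$ such that
$\|\vph\circ\Phi_\pi^n-\vph\circ\Phi_\pi\|\to0$ for all $\vph\in M_*$.
From $\Phi_\pi^n\circ\al_\pi^n=\id$ we obtain $\Phi_\pi\circ\al_\pi=\id$.
An irreducible inclusion has at most one normal conditional expectation.
So $\Phi_\pi$ corresponds to $\phi_{\rho_\pi}$ under $Q_\pi\cong M$. Set
\begin{equation}\label{eq:basis}
v_j^{\pi,n}=\sum_is_i^\pi W_n(\pi)_{ij}.
\end{equation}
These are isometries whose range projections sum to $1$. The map
$\Phi_\pi^n$ corresponds to
$\phi^n(x)=(\dim\pi)^{-1}\sum_j(v_j^{\pi,n})^*xv_j^{\pi,n}$, which
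satisfies
\[
\phi^n(v_j^{\pi,n}x)=(\dim\pi)^{-1}xv_j^{\pi,n}.
\]
Hence the sequences \eqref{eq:basis} form a basis of
$V_{\dim\pi}(\rho_\pi)$. By Lemma \ref{lem:rules} (3), the same is true
when $\pi$ is reducible.
\end{proof}

\begin{cor}\label{cor:minimal}
Let $M$ be a non-full factor, and let $G$ be a compact metrizable group.
Then $M$ is the fixed point algebra of a minimal action of $G$ on a factor.
Every type II$_1$ factor with property $\Gamma$ has an irreducible
subfactor of index $n$ for every $n\in\N$.
\end{cor}

\begin{proof}
The crossed product of $M$ by the free action $\al$ contains $M$
irreducibly, and the dual action of $G$ is minimal \cite{NT,MT1}. For
$G=\Z/n\Z$, $\al$ is an outer action of a cyclic group of order $n$. Its
fixed point algebra is an irreducible subfactor of index $n$.
\end{proof}

\subsection{The size of $G_M$}

\begin{thm}\label{thm:size}
Let $M$ be an infinite factor which is not McDuff. If $M$ is full, then
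$G_M$ is trivial. Otherwise every compact metrizable group is a quotient
of $G_M$.
\end{thm}

\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:size} for full
factors.}

Let $\rho\in\mathcal A(M)$, and take a basis $(v_i)_i$ of $V(\rho)$. The
unitary matrix $(g_{ik})$ now has entries in $M_\Om=\C$. Hence
$j_2(v_k)=j_1(y_k)$, where $y_k=\sum_iv_ig_{ik}$. By Lemma
\ref{lem:scales} (2), $y_k\in M$. Since $y_k\in(\id,\rho)$ and
$\sum_ky_ky_k^*=1$, the endomorphism $\rho$ is inner. So $G_M$ has no
non-trivial irreducible representation.
\hfill$\Box$

\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:size} for non-full
factors.}

Theorem \ref{thm:action} gives a fully faithful unitary tensor functor
$\pi\mapsto\rho_\pi$ from $\Rep(G)$ to $\mathcal A(M)$. Let
$(v_j^\pi)_j$ be the basis \eqref{eq:basis}, and let $W(\pi)_{ij}\in M^\om$
be the class of $(W_n(\pi)_{ij})_n$. Sending the $j$-th basis vector of
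$H_\pi$ to $v_j^\pi$ defines a unitary $H_\pi\to F(\rho_\pi)$. It is
natural in $\pi$, because $W_n$ commutes with intertwiners of
representations. It is also monoidal, because
\begin{align*}
U_{\pi,\si}v^{\pi\oti\si}_{(j,l)}
&=\sum_{i,k}\rho_\pi(s_k^\si)s_i^\pi W(\pi)_{ij}W(\si)_{kl}\\
&=\sum_k\rho_\pi(s_k^\si)v_j^\pi W(\si)_{kl}
=v_j^\pi v_l^\si.
\end{align*}
So $F$ restricts to the forgetful functor of $\Rep(G)$. This yields a
continuous homomorphism $G_M\to G$. It is surjective, since
$\pi\mapsto\rho_\pi$ is fully faithful.
\hfill$\Box$

\section{Approximately inner subfactors}

Let $N\subset M$ be an inclusion of infinite factors with minimal
expectation $E$ and finite index $\la$. By \cite[Proposition 2.2]{Po},
approximate innerness of $N\subset M$ is the Markov property of its central
sequence inclusion. We use it in the following form. There is a finite
family $(m_j)_j$ in $M^\om$ such that
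\begin{equation}\label{eq:popa}
E(m_jx)\approx E(xm_j),\qquad E^\om(m_i^*m_j)=\delta_{ij}q_j,\qquad
\sum_jm_jm_j^*=\la,
\end{equation}
where the $q_j$ are projections, and $x$ runs over the unit ball of $M$.

Let $\iota\colon N\to M$ be the inclusion map, and let
$\gamma=\bar\iota\iota\in\End(N)_0$ be the dual canonical endomorphism, so
that $d(\gamma)=\la$. There are isometries $w\in(\id_N,\gamma)$ and
$\bar w\in(\id_M,\iota\bar\iota)$ with
\[
\bar w^*w=\la^{-1/2},\qquad E(\bar w\bar w^*)=\la^{-1},\qquad
\phi_\gamma(y)=E(\bar w^*y\bar w).
\]
For type II$_1$ factors, the next lemma is \cite[Proposition 4.8]{CJP}.

\begin{lem}\label{lem:popa}
The inclusion $N\subset M$ is approximately inner if and only if
$\gamma\in\oInt_\la(N)$.
\end{lem}

\begin{proof}
The map $v\mapsto m=\la^{1/2}\bar w^*v$ is a bounded linear bijection from
$N$ onto $M$, with inverse $m\mapsto\bar\iota(m)w$. The same is true of
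$y\mapsto x=\la^{1/2}y\bar w$, by taking adjoints. For corresponding
elements we have
\[
E(mx)=\la\phi_\gamma(vy),\qquad E(xm)=yv,\qquad E(m^*m')=v^*v'.
\]
So the first condition in \eqref{eq:popa} says that $v_j\in V_\la(\gamma)$.
The second says that the $v_j$ are partial isometries with orthogonal
ranges. Let $e=\sum_jv_jv_j^*$. The third condition then says that
$\bar w^*e\bar w=1$. Since $\phi_\gamma$ acts faithfully on $N^\om$, this
is equivalent to $e=1$. Now use Definition \ref{def:app} in one direction
and Proposition \ref{prop:MT} (1) in the other.
\end{proof}

Let $\mathcal I(N)$ be the set of indices of irreducible approximately
inner extensions of $N$. Let $\mathcal C(R_0)$ be the set of indices of
irreducible subfactors of the hyperfinite type II$_1$ factor $R_0$.

\begin{thm}\label{thm:sub}
Let $N$ be an infinite factor.
\begin{enumerate}
\item Suppose that $N$ is not McDuff. Then every approximately inner
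extension of $N$ has integer index. Up to isomorphisms fixing $N$, the
irreducible ones correspond bijectively to the conjugacy classes of pairs
$(H,\xi)$. Here $H$ is an open subgroup of $G_N$, and $\xi$ is an
irreducible projective unitary representation of $H$, taken up to
projective equivalence. The index is $[G_N:H](\dim\xi)^2$.
\item If $N$ is full, then $\mathcal I(N)=\{1\}$. If $N$ is neither full
nor McDuff, then $\mathcal I(N)=\N$.
\item If $N$ is McDuff, then $\mathcal I(N)\supset\mathcal C(R_0)$.
\end{enumerate}
In particular, $N$ is McDuff if and only if it has an approximately inner
extension of non-integer index.
\end{thm}

\begin{proof}
(1) The first assertion follows from Lemmas \ref{lem:popa} and
\ref{lem:rank}. By Longo's theorem \cite{L,BKLR}, irreducible finite index
extensions of $N$ correspond to irreducible Q-systems in $\End(N)_0$. By
Lemma \ref{lem:popa} and Theorem \ref{thm:tannaka}, the approximately inner
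ones correspond to irreducible Q-systems in $\Rep(G_N)$. These are the
finite dimensional $C^*$-algebras $B$ with an ergodic action of $G_N$, and
the index is $\dim B$.

The group $G_N$ permutes the simple summands of $B$ transitively. The
stabilizer $H$ of one summand is open, and it acts ergodically on that
matrix algebra, hence through an irreducible projective representation
$\xi$. The algebra $B$ is induced from this action of $H$. Conversely,
every pair $(H,\xi)$ gives such an algebra, of dimension
$[G_N:H](\dim\xi)^2$.

(2) This follows from (1) and Theorem \ref{thm:size}. In the non-full case,
take for $H$ the kernel of a surjection $G_N\to\Z/n\Z$, and let $\xi$ be
trivial.

(3) Let $R_{0,1}$ be the hyperfinite type II$_\infty$ factor, so that
$N\cong N\oti R_{0,1}$. After tensoring with $B(\ell^2)$, an irreducible
subfactor of $R_0$ of index $\la$ takes the form
$\rho(R_{0,1})\subset R_{0,1}$. By \cite[Lemma 2.15]{MT}, $\rho$ is
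approximately inner of some rank. By Theorem \ref{thm:conj} and Proposition
\ref{prop:MT} (3), $\brho\rho\in\oInt_\la(R_{0,1})$. Tensoring a basis with
$1$, we get $\id\oti\brho\rho\in\oInt_\la(N\oti R_{0,1})$. Lemma
\ref{lem:popa} now gives $\la\in\mathcal I(N)$.

The last assertion holds because $4\cos^2(\pi/5)\in\mathcal C(R_0)$
\cite{J}.
\end{proof}

\begin{rem}\label{rem:last}
By Lemma \ref{lem:central}, a factor is McDuff as soon as it has one
approximately inner endomorphism which is not centrally trivial. So the
McDuff property is a necessary hypothesis in classification theorems for
approximately inner and centrally free actions, such as those in
\cite{Oc,MT1}.

The McDuff case of Theorem \ref{thm:sub} remains incomplete. For
$N=R_{0,1}$, the set $\mathcal I(N)$ is $\mathcal C(R_0)$ itself. Wan and
Wu \cite{WW} proved that this set contains $[16,\infty)$, but it has not
been determined. Our method needs $M_\om$ to be abelian, and it gives no
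information on that question.
\end{rem}

\end{document}
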